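\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\artanh}{artanh}

\title[Rate of escape, Poisson boundary and the first $\ell^2$-Betti number]
{Rate of Escape and Poisson Boundary of Random Walks on Groups with Positive
First $\ell^2$-Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an infinite, finitely generated group with first $\ell^2$-Betti
number $\beta$. We show that a symmetric random walk of finite range on $\Gamma$
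has rate of escape $2\beta$ with respect to its own effective resistance. This
gives lower bounds for the speed and the entropy of simple random walk, which for
$\beta>0$ are attained exactly on trees. For $\beta>0$ we also identify the
Poisson boundary of every non-degenerate random walk with finite first moment: it
is the horofunction boundary of the resistance metric. More generally, on a
non-amenable group the Poisson boundary is generated by any single non-trivial
$\ell^p$-cocycle. No action on a tree or hyperbolic space is needed, and the
results apply to certain torsion groups and simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $(Z_n)_{n\geq 0}$ be a random walk on an infinite group $\Gamma$. One wants to
know how fast it escapes, and where it goes. The first question asks for the
\textit{rate of escape}, the limit of $l(Z_n)/n$ for a length function $l$. The
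second asks for the \textit{Poisson boundary}, the measure space which represents
all bounded harmonic functions. On a free product both can be answered, because
the blocks of the normal form of $Z_n$ stabilize one after the other. In this
paper we replace the blocks by an electric current. This allows us to treat all
groups whose first $\ell^2$-Betti number $\beta=\beta(\Gamma)$ is positive.

We recall what is known. The rate of escape exists by the theorem of Kingman
\cite{kingman}, but formulas for it are rare. For free products they were found by
Mairesse and Math\'eus \cite{mairesse} and by Gilch \cite{gilch}, who gave three
formulas for the rate with respect to the block length. For general groups one has
inequalities. Lyons, Pichot and Vassout \cite{lpv} proved that the isoperimetric
constant of a Cayley graph is at least $2\beta$. Combined with Cheeger's
inequality and a theorem of Gou\"ezel, Math\'eus and Maucourant \cite{gmm}, this
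bounds the entropy of simple random walk on a Cayley graph of degree $d$ from
below by $2x\artanh x$, where $x=2\beta/d$. Division by $\log(d-1)$ gives a bound
for the speed. For fixed $\beta$ these bounds have orders $d^{-2}$ and
$d^{-2}/\log d$.

The Poisson boundary of a group with infinitely many ends, in particular of a free
product, was identified by Woess \cite{woess-ends} for walks of finite range.
Kaimanovich \cite{kaimanovich} treated this case, hyperbolic groups and many
others under moment conditions. Chawla, Forghani, Frisch and Tiozzo \cite{cfft}
removed the moment conditions and covered all acylindrically hyperbolic groups,
assuming finite entropy only. These results use a hyperbolic geometry on which the
group acts. On the analytic side, $\beta>0$ holds if and only if there are
non-constant harmonic functions of finite energy \cite{bekka-valette}. Functions
of finite energy converge along the random walk \cite{alp}, and Gournay
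\cite{gournay} used such boundary values to study $\ell^p$-cohomology. They define
a quotient of the Poisson boundary. For planar graphs, Georgakopoulos
\cite{georgakopoulos} showed that a boundary built from electric currents is the
whole Poisson boundary. We know of no such result for general groups.

Our aim is to prove one, and to obtain the corresponding results on the rate of
escape. After some preparations in Section \ref{prelim}, we show in Section
\ref{rate} that the free effective resistance $R$ of a symmetric walk of finite
range satisfies
$$
\frac{R(e,Z_n)}{n}\ \xrightarrow{n\to\infty}\ 2\beta \quad\textrm{almost surely.}
$$
This is a short consequence of two known ideas: the expression of $\beta$ by
currents \cite[Section 10.8]{lyons-peres}, and the linear growth of the second
moment of harmonic cocycles \cite{lee-peres,erschler-ozawa}. In Section
\ref{compare} we deduce that the speed of simple random walk is at least
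$2\beta/d$, and we prove a lower bound for its entropy which also has order $1/d$.
For $\beta>0$, either bound is attained only when $\Gamma$ is a free product of
copies of $\ZZ$ and $\ZZ/2$ with its standard generators. Section \ref{poisson}
contains the main result, Theorem \ref{main}: on a non-amenable group, the limit
along the walk of any non-trivial cocycle with values in $\ell^p(\Gamma)$
generates the whole Poisson boundary. For $\beta>0$ it follows that the unit
current from $e$ to $Z_\infty$ is a complete description of the behaviour at
infinity, and that harmonic functions of finite energy are dense in the bounded
harmonic functions. We also bound the error in the convergence to the asymptotic
entropy. Examples are given in Section \ref{examples}, and the limits of the
method are discussed in Section \ref{remarks}.

\section{Cocycles and Currents}\label{prelim}

\subsection{Random Walks and Cocycles}\label{cocycles}

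Let $\Gamma$ be a countably infinite group with identity $e$, and let $\mu$ be a
probability measure on it. We always assume that $\mu$ is \textit{non-degenerate},
that is, its support generates $\Gamma$ as a semigroup. The random walk is
$Z_n=g_1\cdots g_n$, where the increments $g_i$ are independent with law $\mu$.
Shannon entropy is denoted by $H$. If $H(\mu)<\infty$, then
$h=\lim_n H(Z_n)/n=\inf_n H(Z_n)/n$ is the \textit{asymptotic entropy}.

Let $X$ be a countable set on which $\Gamma$ acts freely, and let $1<p<\infty$.
The group acts on real functions on $X$ by $(\lambda(g)f)(x)=f(g^{-1}x)$. A
\textit{cocycle} is a map $b:\Gamma\to\ell^p(X)$ with
$$
b(gg')=b(g)+\lambda(g)\,b(g')\quad\textrm{for all } g,g'\in\Gamma .
$$
It is \textit{trivial} if $b(g)=u-\lambda(g)u$ for some $u\in\ell^p(X)$, and
\textit{integrable} if $\sum_g\mu(g)\|b(g)\|<\infty$. In the latter case we put
$b(\mu)=\sum_g\mu(g)b(g)$, and we call $b$ \textit{harmonic} if $b(\mu)=0$. Note
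that $b(g^{-1})=-\lambda(g^{-1})b(g)$.

In this subsection and the next, $\Gamma$ is non-amenable. Then
$\lambda(\mu)=\sum_g\mu(g)\lambda(g)$ has spectral radius less than $1$ on
$\ell^2(\Gamma)$; see Day \cite{day}. It is a contraction on $\ell^1$ and
$\ell^\infty$. By interpolation there are $C<\infty$ and $\rho<1$ such that, on
$\ell^p(X)$,
\begin{equation}\label{gap}
\|\lambda(\mu)^n\|\leq C\rho^n\quad\textrm{for all } n\geq 0.
\end{equation}

\begin{Lemma}\label{harmonic}
Let $b$ be an integrable cocycle, and put
$$
v=\sum_{n\geq 0}\lambda(\mu)^n\,b(\mu),\qquad \bar b(g)=b(g)+\lambda(g)v-v.
$$
Then $\bar b$ is a harmonic cocycle. It vanishes if and only if $b$ is trivial.
\end{Lemma}

\begin{proof}
The series converges by (\ref{gap}), and $v-\lambda(\mu)v=b(\mu)$. Hence
$\bar b(\mu)=0$. If $b(g)=u-\lambda(g)u$, then $v=u$ and $\bar b=0$. The converse
is clear.
\end{proof}

\subsection{Limit of the Random Walk}

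We let $\Gamma$ act on $\RR^X$ by the affine maps
$g\cdot\eta=b(g)+\lambda(g)\eta$. The next proposition replaces the stabilization
of the blocks in a free product. Compare with Gournay \cite{gournay}.

\begin{Prop}\label{limit}
Let $b$ be an integrable cocycle. Then $b(Z_n)$ almost surely converges pointwise
on $X$ to a random function $\xi$, and the following hold.
\begin{itemize}
\item[(i)] There is $K<\infty$ with $\EE\,|\xi(x)-b(Z_n)(x)|\leq K\rho^n$ for all
$x\in X$ and $n\geq 0$. Moreover, $\EE\,\xi=v$.
\item[(ii)] $\xi=b(Z_n)+\lambda(Z_n)\xi^{(n)}$, where $\xi^{(n)}$ has the law of
$\xi$ and is independent of $g_1,\dots,g_n$.
\item[(iii)] If $b$ is non-trivial, there are $x_0\in X$ and $\varepsilon>0$ such
that
\begin{equation}\label{spread}
\PP\bigl[\,|\xi(x_0)-a|>3\varepsilon\,\bigr]\geq 2\varepsilon
\quad\textrm{for all } a\in\RR .
\end{equation}
\end{itemize}
\end{Prop}

\begin{proof}
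We have $b(Z_{n+1})-b(Z_n)=\lambda(Z_n)b(g_{n+1})$. The function
$\varphi=\sum_g\mu(g)|b(g)|$ belongs to $\ell^p(X)$, and
$$
\EE\,\bigl|\lambda(Z_n)b(g_{n+1})\bigr|(x)=\bigl(\lambda(\mu)^n\varphi\bigr)(x)
\leq C\rho^n\|\varphi\|.
$$
Summation over $n$ gives the convergence and the estimate in (i). The increment
has mean $\lambda(\mu)^nb(\mu)$, so $\EE\,\xi=v$. For (ii), let $\xi^{(n)}$ be the
limit formed with the increments $g_{n+1},g_{n+2},\dots$ and use the cocycle
identity.

Suppose that every coordinate of $\xi$ is almost surely constant. Then $\xi=v$,
and (ii) gives $b(g)=v-\lambda(g)v$ on the support of $\mu$, hence on $\Gamma$. So
for non-trivial $b$ there are $x_0$ and $a_1<a_2$ such that both
$[\xi(x_0)\leq a_1]$ and $[\xi(x_0)\geq a_2]$ have positive probability. Then
(\ref{spread}) holds for all sufficiently small $\varepsilon$.
\end{proof}

Let $\nu$ be the law of $\xi$. The limit $\xi$ is an equivariant function of the
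path which is invariant under the time shift. Thus $(\RR^X,\nu)$ is a
\textit{$\mu$-boundary}, that is, an equivariant quotient of the Poisson boundary.
To decide whether it is the whole boundary we use the following criterion.

\begin{Th}[Kaimanovich]\label{criterion}
Assume $H(\mu)<\infty$. Let $\xi$ be the limit point of the walk in a
$\mu$-boundary, and write $p_n^\xi(y)=\PP[Z_n=y\mid\xi]$. There is a constant
$h'\in[0,h]$ such that
$$
-\frac1n\log p_n^\xi(Z_n)\to h'\ \textrm{ almost surely},\qquad
H(Z_n)-H(Z_n\mid\xi)=n(h-h')\ \textrm{ for all } n.
$$
The $\mu$-boundary is the Poisson boundary if and only if $h'=0$.
\end{Th}

See \cite[Section 4]{kaimanovich} for the proof; $h-h'$ is the Furstenberg entropy
of the $\mu$-boundary.

\subsection{The Resistance Metric}\label{network}

Now let $\Gamma$ be infinite and finitely generated, amenable or not. Fix a
symmetric, finitely supported, non-degenerate probability measure $\kappa$. Put
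$S=\supp\kappa\setminus\{e\}$ and let $|\cdot|$ be the word length with respect to
$S$. The pair $(x,s)\in\Gamma\times S$ is the oriented edge from $x$ to $xs$, and
it has conductance $\kappa(s)$. The facts on networks recalled here can be found
in Lyons and Peres \cite[Chapters 2, 9 and 10]{lyons-peres}.

Let $\cE$ be the Hilbert space of functions $\theta$ on $\Gamma\times S$ with
$\theta(xs,s^{-1})=-\theta(x,s)$ and
$$
\|\theta\|^2=\frac12\sum_{x,s}\frac{\theta(x,s)^2}{\kappa(s)}<\infty .
$$
Up to an equivalent norm, it is an invariant subspace of $\ell^2(\Gamma\times S)$.
The unit flow $\chi^{x,s}$ along one edge satisfies
$\langle\theta,\chi^{x,s}\rangle=\theta(x,s)/\kappa(s)$. We write
$$
\nabla f(x,s)=\kappa(s)\bigl(f(x)-f(xs)\bigr),\qquad
\dv\theta(x)=\sum_{s\in S}\theta(x,s).
$$
There is an invariant orthogonal decomposition $\cE=\cS\oplus\cC\oplus\cH$. Here
$\cS$ is the closed span of the gradients $\nabla 1_x$, $\cC$ is the closed span
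of the unit flows around cycles, and $\cH$ consists of the gradients of harmonic
functions of finite energy. A flow is orthogonal to $\cS$ if and only if its
divergence vanishes. The \textit{first $\ell^2$-Betti number} is the von Neumann
dimension of $\cH$:
\begin{equation}\label{betti}
\beta=\frac12\sum_{s\in S}\kappa(s)\,\|P_{\cH}\,\chi^{e,s}\|^2 ,
\end{equation}
where $P_\cH$ is the orthogonal projection. It depends only on $\Gamma$, and it
vanishes if $\Gamma$ is amenable \cite{cheeger-gromov,bekka-valette}.

The \textit{free current} $c(g)$ from $e$ to $g$ is the projection onto
$\cS\oplus\cH$ of the unit flow along a path from $e$ to $g$. It does not depend
on the path, so $c$ is a cocycle. The \textit{free effective resistance} is
$R(x,y)=\|c(x^{-1}y)\|^2$. Both are limits of the corresponding objects in finite
subnetworks. Consequently:
\begin{itemize}
\item[(a)] $R$ is a left-invariant metric, and $R(e,s)\leq1/\kappa(s)$, with
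strict inequality if the edge $(e,s)$ lies on a cycle;
\item[(b)] $|c(g)|\leq1$ on every edge, and $\dv c(g)=1_e-1_g$;
\item[(c)] $c(g)=\nabla U$ for a function $U$ which attains its maximum at $e$.
\end{itemize}
We denote by $c_\cS$ and $c_\cH$ the two components of $c$.

\begin{Lemma}\label{components}
\begin{itemize}
\item[(i)] $c(\kappa)=\nabla1_e$, \ $c_\cH(\kappa)=0$ \ and \
$\sum_s\kappa(s)\|c_\cH(s)\|^2=2\beta$.
\item[(ii)] Suppose that the $\kappa$-walk is transient, with Green function $G$,
and let $w=\nabla G(e,\cdot)$. Then $c_\cS(g)=w-\lambda(g)w$ for all $g\in\Gamma$.
Moreover, $w(e,s)>0$ for all $s\in S$, and $\sum_sw(e,s)=1$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $\sum_s\kappa(s)\chi^{e,s}=\nabla1_e\in\cS$. Together with (\ref{betti})
this gives (i).

In the transient case $w$ is the unit current from $e$ to infinity. It lies in
$\cS$ and $\dv w=1_e$. Hence $c(g)-w+\lambda(g)w$ has divergence zero, which
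proves the formula for $c_\cS$. If $w(e,s)\leq0$, then $G(e,s)=G(e,e)$. By
symmetry the walk would then go almost surely from $e$ to $s$ and from $s$ back to
$e$, contradicting transience.
\end{proof}

\section{Harmonic Cocycle Technique}\label{rate}

In this section we compute the rate of escape with respect to $R$. If $\mu$ has
finite first moment, that is, $\sum_g\mu(g)|g|<\infty$, then by (a) and Kingman's
theorem $R(e,Z_n)/n$ converges to a constant $\ell_R(\mu)$, almost surely and in
the mean. It is therefore enough to compute expectations. For a harmonic cocycle
$b$ with values in $\cE$ and with square integrable norm, $b(Z_n)$ is a
martingale. Its increments are orthogonal, so
\begin{equation}\label{martingale}
\EE\,\|b(Z_n)\|^2=n\sum_g\mu(g)\,\|b(g)\|^2 .
\end{equation}

\begin{Th}\label{resistance}
Let $\Gamma$ be infinite and finitely generated. For the walk with $\mu=\kappa$,
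$$
\frac{R(e,Z_n)}{n}\ \xrightarrow{n\to\infty}\ 2\beta\quad\textrm{almost surely.}
$$
\end{Th}

\begin{proof}
By Lemma \ref{components}(i) and (\ref{martingale}),
$$
\EE\,R(e,Z_n)=2\beta n+\EE\,\|c_\cS(Z_n)\|^2 .
$$
If the walk is transient, the last term is at most $4\|w\|^2$ by Lemma
\ref{components}(ii). If it is recurrent, then $R(e,Z_n)=0$ infinitely often. So
$\ell_R(\kappa)=0$, and the displayed equation forces $\beta=0$.
\end{proof}

Thus the limit does not depend on $\kappa$. For other step distributions there is
still a formula.

\begin{Prop}\label{general}
Let $\Gamma$ be non-amenable and let $\mu$ have finite first moment. Then
$$
\ell_R(\mu)=\sum_g\mu(g)\,\|c(g)+\lambda(g)v-v\|^2,\quad\textrm{where }\
v=\sum_{n\geq0}\lambda(\mu)^nc(\mu).
$$
If $\kappa(g)=\frac12\bigl(\mu(g)+\mu(g^{-1})\bigr)$ for all $g$, then
$\ell_R(\mu)\geq2\beta$.
\end{Prop}

\begin{proof}
The harmonic cocycle $\bar c$ of Lemma \ref{harmonic} differs from $c$ by at most
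$2\|v\|$ in norm. The formula follows from (\ref{martingale}).

Since $\|\bar c(g^{-1})\|=\|\bar c(g)\|$, under the last assumption we may replace
$\mu$ by $\kappa$ in the sum. Projecting onto $\cH$ and writing $u=P_\cH v$, we
obtain
$$
\ell_R(\mu)\geq\sum_s\kappa(s)\,\|c_\cH(s)+\lambda(s)u-u\|^2 .
$$
The mixed terms vanish, because $\kappa$ is symmetric and $c_\cH(\kappa)=0$:
$$
\sum_s\kappa(s)\,\langle c_\cH(s),\lambda(s)u-u\rangle
=-\sum_s\kappa(s)\,\langle c_\cH(s^{-1})+c_\cH(s),u\rangle=0 .
$$
Lemma \ref{components}(i) completes the proof.
\end{proof}

\section{Comparison with Free Products}\label{compare}

We now turn to the \textit{speed} $\ell=\lim_n|Z_n|/n$ and to the entropy.
\textit{Simple random walk} is the case where $\mu=\kappa$ is uniform on $S$, and
we then write $d=|S|$. The Cayley graph is a tree if and only if $\Gamma$ is a
free product of copies of $\ZZ$ and $\ZZ/2$ with its standard generators. In that
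case $R(e,g)=d\,|g|$, and
\begin{equation}\label{tree}
\ell=\frac{d-2}{d},\qquad 2\beta=d-2,\qquad h=\frac{d-2}{d}\log(d-1).
\end{equation}

\begin{Th}\label{speed}
Let $\mu$ be finitely supported, and let $\kappa$ be its symmetrization. Then
$$
\ell\ \geq\ 2\beta\,\min_{s\in S}\kappa(s).
$$
In particular, simple random walk has speed $\ell\geq2\beta/d$. If $\beta>0$,
equality holds for simple random walk if and only if the Cayley graph is a tree.
\end{Th}

\begin{proof}
We may assume $\beta>0$. By (a) we have $R(e,g)\leq|g|/\min_s\kappa(s)$, so the
inequality follows from Proposition \ref{general}. On trees we have equality by
(\ref{tree}).

Consider simple random walk, and suppose that the set $S_0$ of all $s\in S$ whose
edges lie on cycles is non-empty. Let $N(g)$ be the number of letters from $S_0$
in some geodesic word for $g$. By (a) there is $\delta>0$ with
$$
R(e,g)\leq d\,|g|-\delta N(g)\quad\textrm{for all } g.
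$$
It remains to show that $\liminf_n N(Z_n)/n>0$. If $S_0=S$, this holds because
$\ell\geq2\beta/d>0$. Otherwise all edges with labels in $S_1=S\setminus S_0$ are
bridges, and contracting the cosets of $\langle S_0\rangle$ produces a tree. An
alternating product of non-trivial elements of $\langle S_0\rangle$ and
$\langle S_1\rangle$ describes a path without backtracking in this tree. Hence
$\Gamma=\langle S_0\rangle\ast\langle S_1\rangle$. If $g$ has $m$ blocks, then
$N(g)\geq(m-1)/2$. Since $\beta>0$, the group is not $\ZZ/2\ast\ZZ/2$. Therefore
the block length has positive rate of escape by \cite[Sections 4 and 5]{gilch}.
\end{proof}

For the entropy we let the current guess the first step of the walk.

\begin{Lemma}\label{guess}
Consider simple random walk on a non-amenable group, and let
$\theta=\lim_nc(Z_n)$. Then $\theta(e,\cdot)$ is almost surely a probability
vector on $S$, and
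$$
\EE\,\theta(e,g_1)=\frac{2\beta+1}{d}.
$$
\end{Lemma}

\begin{proof}
The limit exists by Proposition \ref{limit}. The first claim follows from (b), (c)
and transience. By Proposition \ref{limit}(i) and Lemma \ref{components}(i),
$\EE\,\theta=\sum_n\lambda(\kappa)^n\nabla1_e=w$. Proposition \ref{limit}(ii) and
Lemma \ref{components}(ii) now give
$$
\EE[\theta\mid g_1=s]=c(s)+\lambda(s)w=c_\cH(s)+w .
$$
Moreover,
$c_\cH(s)(e,s)=\kappa(s)\langle c_\cH(s),\chi^{e,s}\rangle=\kappa(s)\|c_\cH(s)\|^2$.
Therefore
$$
\EE\,\theta(e,g_1)=\frac1d\sum_{s\in S}\Bigl(\kappa(s)\|c_\cH(s)\|^2+w(e,s)\Bigr)
=\frac{2\beta+1}{d}. \qedhere
$$
\end{proof}

\begin{Th}\label{entropy}
If $\beta>0$, then the entropy of simple random walk satisfies
$$
h\ \geq\ \frac{2\beta+1}{d}\,\log(2\beta+1)
+\frac{d-2\beta-1}{d}\,\log\frac{d-2\beta-1}{d-1}\,.
$$
Equality holds if and only if the Cayley graph is a tree.
\end{Th}

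\begin{proof}
Put $q=(2\beta+1)/d$. The speed on any Cayley graph of degree $d$ is at most the
speed on the tree, so Theorem \ref{speed} gives $1/d<q\leq(d-1)/d$. For $t\in S$
let $Q_t$ be the probability vector on $S$ with mass $q$ at $t$ and mass
$(1-q)/(d-1)$ at every other point. Let $\pi_\theta$ be the conditional law of
$g_1$ given $\theta$. For every $t$ we have
\begin{equation}\label{gibbs}
H(\pi_\theta)\leq-\sum_{s\in S}\pi_\theta(s)\log Q_t(s),
\end{equation}
with equality only if $\pi_\theta=Q_t$. Average over $t$ with the weights
$\theta(e,t)$ and take expectations. By Lemma \ref{guess} we obtain Fano's bound
$$
H(g_1\mid\theta)\leq-q\log q-(1-q)\log\frac{1-q}{d-1}.
$$
Theorem \ref{criterion} with $n=1$ gives $h\geq\log d-H(g_1\mid\theta)$, and the
inequality follows. On trees it is an equality by (\ref{tree}).

Suppose that equality holds. The vectors $Q_t$ are distinct, so (\ref{gibbs})
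shows that $\theta(e,\cdot)$ is almost surely a point mass. Assume that some edge
$(e,s)$ lies on a cycle, and let $t\neq s$ be the other neighbour of $e$ on this
cycle. Since $\EE\,\theta(e,s)=w(e,s)>0$, with positive probability
$\theta(e,s)=1$ and $\theta(e,t)=0$. By (b) and (c), $\theta=\nabla U$, where $U$
is harmonic on $\Gamma\setminus\{e\}$ and maximal at $e$. On the above event
$U(t)=U(e)>U(s)$. But $t$ and $s$ are joined by a path avoiding $e$, which
contradicts the maximum principle. So the graph is a tree.
\end{proof}

\section{The Poisson Boundary}\label{poisson}

We return to the setting of Subsection \ref{cocycles}. Throughout, $\Gamma$ is
non-amenable and $b$ is a non-trivial integrable cocycle. Its limit is $\xi$, and
$x_0$, $\varepsilon$ are as in (\ref{spread}). Call $y\in\Gamma$ \textit{marked}
if $|\xi(yx_0)|>\varepsilon$. The set of marked elements depends only on $\xi$. We
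shall see that the walk is at a marked element with probability bounded away from
zero, and that there are very few marked elements. The plan of locating the walk
in a small set read off from the boundary point is due to Kaimanovich
\cite{kaimanovich}; see also \cite{lyons-peres-lamp,cfft}. Here the small set is
produced by the $\ell^p$-norm and not by a geometry.

\begin{Lemma}\label{often}
For every $n\geq0$, $\PP[Z_n\textrm{ is marked}\,]\geq2\varepsilon$.
\end{Lemma}

\begin{proof}
By Proposition \ref{limit}(ii),
\begin{equation}\label{atwalk}
\xi(Z_nx_0)=b(Z_n)(Z_nx_0)+\xi^{(n)}(x_0).
\end{equation}
The two terms are independent. Condition on the first one and apply
(\ref{spread}).
\end{proof}

\begin{Lemma}\label{few}
For every $a>0$ there is an integer $M$ with the following property. Let $n$ be
large, and let $B\subset\Gamma$ be a fixed set with $|B|\leq e^{an}$. Then with
probability at least $1-e^{-n}$, the number of marked elements of $B$ is at most
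$\bigl(2\|b(Z_{Mn})\|/\varepsilon\bigr)^p$.
\end{Lemma}

\begin{proof}
By Proposition \ref{limit}(i) and Markov's inequality,
$$
\PP\Bigl[\exists\,y\in B:\ \bigl|\xi(yx_0)-b(Z_{Mn})(yx_0)\bigr|>\varepsilon/2\Bigr]
\leq\frac{2K}{\varepsilon}\,e^{an}\rho^{Mn}.
$$
If $\rho^M\leq e^{-a-2}$, this is at most $e^{-n}$ for large $n$. Outside this
event, $|b(Z_{Mn})|$ exceeds $\varepsilon/2$ at $yx_0$ for every marked $y\in B$.
These points are distinct, because the action on $X$ is free. The bound follows
from the definition of the $\ell^p$-norm.
\end{proof}

\begin{Th}\label{main}
Let $\Gamma$ be a countable non-amenable group, and let $\mu$ be non-degenerate
with $H(\mu)<\infty$. Let $b$ be a non-trivial integrable cocycle with values in
$\ell^p(X)$, where $1<p<\infty$ and $\Gamma$ acts freely on $X$. Then $\RR^X$,
with the law $\nu$ of $\xi=\lim_nb(Z_n)$, is the Poisson boundary of
$(\Gamma,\mu)$.
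\end{Th}

\begin{proof}
Let $B_n$ be the set of products $y_1\cdots y_n$ with
$\mu(y_1)\cdots\mu(y_n)\geq e^{-(H(\mu)+1)n}$. Then $|B_n|\leq e^{(H(\mu)+1)n}$,
and $\PP[Z_n\in B_n]\to1$ by the law of large numbers. Let $A_n=A_n(\xi)$ be the
set of marked elements of $B_n$. We have
$\EE\,\|b(Z_{Mn})\|\leq Mn\,\EE\,\|b(g_1)\|$. So Lemma \ref{few} gives
$\PP[|A_n|\leq n^{2p}]\to1$. Together with Lemma \ref{often} this yields
\begin{equation}\label{caught}
\liminf_{n\to\infty}\ \PP\bigl[Z_n\in A_n,\ |A_n|\leq n^{2p}\bigr]\geq2\varepsilon .
\end{equation}
Suppose that $h'>0$ in Theorem \ref{criterion}. Then
$p_n^\xi(Z_n)\leq e^{-nh'/2}$ with probability tending to $1$. Conditioning on
$\xi$, we get
$$
\PP\bigl[Z_n\in A_n,\ |A_n|\leq n^{2p},\ p_n^\xi(Z_n)\leq e^{-nh'/2}\bigr]
\leq n^{2p}e^{-nh'/2}\ \xrightarrow{n\to\infty}\ 0 .
$$
This contradicts (\ref{caught}). Hence $h'=0$.
\end{proof}

We apply this to the cocycle $c$ of Subsection \ref{network}. By (b), the map $c$
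embeds $\Gamma$ as a discrete subset of the compact space
$[-1,1]^{\Gamma\times S}$. Let $\partial_R\Gamma$ be the set of its accumulation
points. These are unit flows from $e$ to infinity, and $\Gamma$ acts continuously
on them by $g\cdot\theta=c(g)+\lambda(g)\theta$. We have
$$
R(x,g)-R(e,g)=R(e,x)-2\,\langle c(x),c(g)\rangle ,
$$
and $\langle c(x),c(g)\rangle$ is the voltage difference between $e$ and $x$ for
the current $c(g)$. So pointwise convergence of currents is equivalent to
pointwise convergence of the functions $R(\cdot,g)-R(e,g)$. Thus
$\partial_R\Gamma$ is the horofunction boundary of $(\Gamma,R)$. In potential
theory it is called the Kuramochi boundary of the network; see Kasue \cite{kasue}.

\begin{Cor}\label{kuramochi}
Let $\Gamma$ be finitely generated and non-amenable. Let $\mu$ be non-degenerate
with $H(\mu)<\infty$ and $\sum_g\mu(g)\sqrt{|g|}<\infty$. Then $Z_n$ converges
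almost surely to a point of $\partial_R\Gamma$. With the hitting distribution,
$\partial_R\Gamma$ is the Poisson boundary if and only if $\beta>0$.
\end{Cor}

\begin{proof}
By (a), $\|c(g)\|^2\leq|g|/\min_s\kappa(s)$, so $c$ is integrable. Convergence
follows from Proposition \ref{limit} and transience. If $\beta>0$, then $c$ is
unbounded by Theorem \ref{resistance}, hence non-trivial, and Theorem \ref{main}
applies. If $\beta=0$, then $c(g)=w-\lambda(g)w$, so $\partial_R\Gamma=\{w\}$.
The Poisson boundary of a non-amenable group is never a point
\cite{kaimanovich-vershik}.
\end{proof}

Both assumptions on $\mu$ hold if it has finite first moment. Symmetry is not
required, and one compact space serves for all these measures. For symmetric
measures we obtain a dichotomy without any moment condition. Here the
\textit{energy} of $f:\Gamma\to\RR$ is
$\frac12\sum_{x,g}\mu(g)\bigl(f(xg)-f(x)\bigr)^2$.

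\begin{Cor}\label{dense}
Let $\mu$ be symmetric and non-degenerate with finite entropy on a countable
non-amenable group. Then either all harmonic functions of finite energy are
constant, or every bounded harmonic function is the pointwise limit of a uniformly
bounded sequence of harmonic functions of finite energy.
\end{Cor}

\begin{proof}
Let $f$ be a non-constant harmonic function of finite energy, and put
$$
b(g)(x)=f(x^{-1}g)-f(x^{-1}),\qquad x\in X=\Gamma .
$$
This is a non-zero, integrable, harmonic cocycle with values in $\ell^2(\Gamma)$.
It is non-trivial by Lemma \ref{harmonic}. By Theorem \ref{main}, every bounded
harmonic function has the form $y\mapsto\int F(y\cdot\eta)\,d\nu(\eta)$ with $F$
bounded and measurable. Now $F$ is the $\nu$-almost everywhere limit of a
uniformly bounded sequence of Lipschitz functions of finitely many coordinates.
All translates of $\nu$ are absolutely continuous with respect to $\nu$. So it
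suffices to show that for such a Lipschitz function $F$, the harmonic function
$U(y)=\int F(y\cdot\eta)\,d\nu(\eta)$ has finite energy.

The function $u(y)=F(b(y))$ is a Lipschitz function of finitely many left
translates of $f$, so it has finite energy. Let $P$ be the transition operator of
the walk. Then $Pu-u\in\ell^2(\Gamma)$ by Jensen's inequality, and $P^nu\to U$
pointwise by Proposition \ref{limit}. The operator $P$ also satisfies (\ref{gap})
on $\ell^2(\Gamma)$. Hence $U-u=\sum_{n\geq0}P^n(Pu-u)$ lies in $\ell^2(\Gamma)$,
and $U$ has finite energy.
\end{proof}

For finitely supported $\mu$, the second alternative holds exactly when $\beta>0$.
For such measures the proof of Theorem \ref{main} can also be made quantitative.

\begin{Th}\label{logn}
In Theorem \ref{main}, let $\mu$ be finitely supported. Then there is $C'<\infty$
such that
$$
0\leq H(Z_n)-nh\leq C'\log n\quad\textrm{for all } n\geq2 .
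$$
In particular, this holds on every finitely generated group with $\beta>0$.
\end{Th}

\begin{proof}
By Theorems \ref{criterion} and \ref{main}, $H(Z_n)-nh=H(Z_n\mid\xi)$. Let $n$ be
large. Let $\tau$ be the least $j\in\{0,\dots,n\}$ such that $Z_{n+j}$ is marked,
and put $\tau=n+1$ if there is none.

We first show that $\EE\,\tau=O(\log n)$. Choose an integer $k=O(\log n)$ with
$K\rho^k/\varepsilon\leq\min\{\varepsilon,n^{-2}\}$. By Proposition
\ref{limit}(i),
\begin{equation}\label{window}
\PP\bigl[\,|\xi(x_0)-b(Z_k)(x_0)|>\varepsilon\,\bigr]\leq\min\{\varepsilon,n^{-2}\}.
\end{equation}
With (\ref{spread}) this gives
$\PP[\,|b(Z_k)(x_0)-a|>2\varepsilon\,]\geq\varepsilon$ for all $a\in\RR$. Put
$m_j=n+jk$ and
$$
Y_j=b(Z_{m_{j+1}})(Z_{m_j}x_0)
=b(Z_{m_j})(Z_{m_j}x_0)+b(Z_{m_j}^{-1}Z_{m_{j+1}})(x_0).
$$
Given the walk up to time $m_j$, which determines $Y_0,\dots,Y_{j-1}$, we have
$|Y_j|>2\varepsilon$ with probability at least $\varepsilon$. So the first index
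$J$ with $|Y_J|>2\varepsilon$ has $\EE\,J\leq1/\varepsilon$. By (\ref{atwalk}) and
(\ref{window}), outside an event of probability at most $(n+1)/n^2$ we have
$|\xi(Z_{m_j}x_0)-Y_j|\leq\varepsilon$ for all $j$ with $jk\leq n$. In that case
$\tau\leq kJ$. Hence $\EE\,\tau\leq k/\varepsilon+(n+1)^2/n^2=O(\log n)$.

Let $D=|\supp\mu|$. Let $A$ be the set of marked elements among the products of at
most $2n$ elements of $\supp\mu$. Since $\|b(Z_m)\|=O(m)$, Lemma \ref{few} gives a
constant $L\geq1$ such that the event $E=[\,|A|\leq Ln^p\,]$ has probability at
least $1-e^{-n}$. Suppose that we know $\xi$ and $\tau$. If $E$ occurs and
$\tau\leq n$, then $Z_{n+\tau}\in A$, which leaves at most $Ln^pD^\tau$
possibilities for $Z_n$. In all cases there are at most $D^n$ possibilities, and
$D^n\leq D^\tau$ if $\tau=n+1$. Therefore
$$
H(Z_n\mid\xi)\leq\log(n+2)+\log(Ln^p)+\bigl(\EE\,\tau+ne^{-n}\bigr)\log D
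=O(\log n). \qedhere
$$
\end{proof}

The order $\log n$ cannot be improved. For simple random walk on a regular tree of
degree at least $3$, $Z_n$ is uniform on a sphere given $|Z_n|$, so
$H(Z_n)-nh=H(|Z_n|)+O(1)\sim\frac12\log n$.

\section{Examples}\label{examples}

We begin with free products, where the results can be checked against known
values, and then pass to groups where normal forms are not available. The values
of $\beta$ used in the first two subsections are standard; see L\"uck \cite{lueck}.

\subsection{Free Products}
For $\Gamma=\Gamma_1\ast\dots\ast\Gamma_r$ with non-trivial factors and $r\geq2$,
$$
\beta(\Gamma)=r-1+\sum_{i=1}^r\Bigl(\beta(\Gamma_i)-\frac1{|\Gamma_i|}\Bigr),
$$
where $\beta=0$ for finite groups. Theorems \ref{speed} and \ref{entropy} apply to
every finite symmetric generating set, whether or not it lies in the factors.

If it does, then resistances add along the blocks. Take simple random walk on
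$\ZZ/2\ast\ZZ/3$, where $S$ consists of the three non-trivial elements of the
factors. A block from $\ZZ/2$ has resistance $3$, and a block from $\ZZ/3$ has
resistance $2$. The two types alternate, so $R(e,g)=\frac52|g|+O(1)$. Since
$\beta=1/6$, Theorem \ref{resistance} gives $\ell=2/15$, in agreement with
\cite{mairesse}.

Next take $\ZZ/m\ast\ZZ$, generated by all non-trivial elements of $\ZZ/m$ and by
$\pm1\in\ZZ$. Here $d=m+1$ and $\beta=1-1/m$. The word length is at most one more
than twice the number of steps made in the factor $\ZZ$, so $\ell\leq4/d$. Thus
the order $1/d$ in Theorem \ref{speed} is optimal for bounded $\beta$.

\subsection{Groups with Few Relations}
Let $\Gamma$ have a presentation with $k$ generators and $m\leq k-2$ relators.
Then $\beta\geq k-m-1$. For the walk whose increments are uniform on the $2k$
letters, Theorem \ref{speed} gives
$$
\ell\geq\frac{k-m-1}{k}\,,
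$$
whatever the relators are. This is best possible for all $k$ and $m$: equality
holds when the relators are $m$ of the generators.

\subsection{Torsion Groups and Simple Groups}
For every $k\geq2$ and $0<\delta<1$ there are $k$-generated infinite torsion
groups \cite{osin} and $k$-generated infinite simple groups \cite{osin-thom} with
$\beta\geq k-1-\delta$. Such groups are not acylindrically hyperbolic, so
\cite{cfft} does not apply to them. By Corollary \ref{kuramochi}, the space
$\partial_R\Gamma$ is the Poisson boundary of every non-degenerate walk on them
with finite first moment. Theorem \ref{logn} applies to the walks of finite range.

\section{Remarks}\label{remarks}

We close with the scope of the results and what they leave open.

\begin{itemize}
\item[I.] Theorems \ref{main} and \ref{logn} are not restricted to groups with
$\beta>0$, since $p$ is arbitrary. For instance, every non-elementary hyperbolic
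group has non-trivial cocycles with values in $\ell^p(\Gamma)$ for large $p$; see
Bourdon and Pajot \cite{bourdon-pajot}. Our theorems say nothing about groups
which have no such cocycle for any $p$, such as a direct product of two
non-abelian free groups.

\item[II.] For the word metric we have obtained a sharp lower bound and not a
formula. The exact formulas of Section \ref{rate} concern the resistance metric.
They give the speed only when $R$ can be expressed through the word length, as in
the first example.

\item[III.] On acylindrically hyperbolic groups, \cite{cfft} needs finite entropy
only. We need in addition that the cocycle be integrable. We do not know whether
the condition $\sum_g\mu(g)\sqrt{|g|}<\infty$ can be dropped from Corollary
\ref{kuramochi}.
\end{itemize}

\end{document}
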